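\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb R}
\def\M{\mathcal M}
\def\d{\mathrm d}
\def\one{\mathbf 1}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\textbf{Anisotropic virial formula and absence of\\
solitary gravity waves in three dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study steady irrotational gravity water waves in three or more dimensions, over a flat bottom
or in infinite depth. We prove that no nontrivial wave has finite energy, whatever its speed,
amplitude or sign; overhanging and singular surfaces are allowed. For decaying waves of
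non-critical speed whose surface is a graph, we also exclude an energy $O(r^\alpha)$, $\alpha<1$,
in balls of radius $r$. Both results rest on virial identities for anisotropic dilations.
\end{abstract}

\section{Introduction and main results}\label{intro}

In two dimensions, gravity alone can carry a solitary wave on water of finite depth
\cite{AT81,FH54}, but not on deep water \cite{Hur12,IT20}. In three dimensions, waves which decay
in all horizontal directions exist in the presence of surface tension \cite{BGW18,BGW22,GS08}.
Whether they exist under gravity alone is a long-standing question (see \cite{HHS22} for a survey
of the subject). Craig \cite{Cra02} excluded waves of elevation. Wheeler \cite{Whe18} excluded
waves of pure elevation or pure depression in infinite depth, under algebraic decay hypotheses.
These are the closest results known to us, although we have not been able to review the latest
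preprints on water waves. They leave open the case of profiles which change sign. Our purpose is to
show that there is no such wave of finite energy, in any depth.

We first state the equations. Let $d\ge2$ be the horizontal dimension, so that $d=2$ is the physical
case, and write $y=(x,z)\in\R^d\times\R$. The fluid at rest fills $\Omega_0:=\R^d\times(-h,0)$,
where $h\in(0,\infty]$. A wave travelling with velocity $ce_1$, $c\in\R$, under the gravity $g>0$
consists of a fluid domain $\Omega\subset\{z>-h\}$, with free surface $S$, and a real potential
$\phi$ such that
\begin{equation}\label{ww}
\begin{cases}
\Delta\phi=0&\text{in }\Omega,\\
\partial_z\phi=0&\text{on the bottom }z=-h\text{, if }h<\infty,\\
(\nabla\phi-ce_1)\cdot N=0&\text{on }S,\\
p=0&\text{on }S.
\end{cases}
\end{equation}
Here $N$ is a normal vector and $p:=c\partial_1\phi-\frac12|\nabla\phi|^2-gz$ is the pressure. The
kinetic energy, its horizontal components and the potential energy are
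$$
K:=\frac12\int_\Omega|\nabla\phi|^2,\qquad K_j:=\frac12\int_\Omega(\partial_j\phi)^2,\qquad
V:=g\int_{\Omega\triangle\Omega_0}|z|.
$$
If $S$ is the graph of a function $\eta$, then $V=\frac g2\int\eta^2\,\d x$.

Our starting point is an idea from scattering theory. In his work on Lavine's formula
\cite{Tie07}, which builds on \cite{GT07}, Tiedra de Aldecoa replaces the generator of dilations by
a generator adapted to non-spherical regions. The corresponding virial contains a term which
isotropic dilations do not detect. We use no theorem of \cite{Tie07}, but we apply this idea to
\eqref{ww}. Dilating along the direction of propagation, and then across it, we prove that waves of
finite energy satisfy
\begin{equation}\label{virials}
2K_1=K+V\qquad\text{and}\qquad V=K+2K_j,\quad j=2,\ldots,d.
\end{equation}
The difference $x_2\partial_2-x_1\partial_1$ of two generators preserves volume and height, so
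gravity drops out of its virial. What remains has a sign. For $d=2$ one obtains
\begin{equation}\label{main}
\int_\Omega\big[2(\partial_2\phi)^2+(\partial_z\phi)^2\big]=0.
\end{equation}
This leads to our first result: \emph{every wave of finite energy is trivial} (Theorem
\ref{finite}, where the class of waves is made precise).

Our second result concerns waves which decay too slowly to have finite energy. Suppose that $S$ is a
$C^1$ graph, that the wave tends to the rest state at infinity, and that $c^2\ne gh$. We show that
\emph{the wave is trivial as soon as its energy in the ball of radius $r$ is $O(r^\alpha)$ for some
$\alpha<1$} (Theorem \ref{growth}). For $d=2$ and $h<\infty$, this covers all such waves with
$|\eta|+|\nabla\phi|=O(|x|^{-1/2-\varepsilon})$. It is a nonlinear counterpart of Rellich's theorem
\cite{Rel43}, and the exponent $1$ is attained by the linearised equations.

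The paper is organised as follows. Section \ref{dil} sets up the class of waves (Assumption
\ref{energy}) and the truncated generators of dilations. Section \ref{vir} contains the proofs of
\eqref{virials} and of Theorem \ref{finite}. Section \ref{reg} deals with waves of infinite energy,
and ends with remarks and examples. The proofs of two routine lemmas are in the appendix.

The main obstacle to \eqref{virials} is that the momentum flux contains terms linear in
$\nabla\phi$, and finite energy does not make them integrable. We handle them by separating $\phi$
from a vertical average, and by truncating the transverse dilations in regions which are much longer
than they are wide (Definition \ref{fields}).

Several related arguments should be credited. Integral identities for water waves go back to
\cite{LH74,Sta47}, and the first identity of \eqref{virials} is classical for $d=1$. Conservation
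laws are classified in \cite{BO82}, and virial theorems and equipartition of energy are studied in
\cite{AZ23}. Dilating each direction separately is the principle of the tensor virial theorem
\cite{Cha69}. It is also the way de Bouard and Saut \cite{dBS97} excluded solitary waves for the
KP-II equation, which is a long-wave model of \eqref{ww}.

\section{Anisotropic dilations}\label{dil}

In this section we describe the waves under consideration and prepare the test functions for the
virial formula. We begin with some notation.

We write $x=(x_1,x')$ and $u:=\nabla\phi=(u_1,\ldots,u_d,u_z)$. The open ball of radius $r$ about
the origin of $\R^{d+1}$ is $B_r$. Integrals in $\d x$ with no indicated domain are over $\R^d$, and
$C$ is a constant which may change from line to line. If $G$ is a slab or a half-space, $\dot H^1(G)$
is the space of functions which belong to $H^1(G\cap B_r)$ for all $r$ and have their gradient in
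$L^2(G)$. We put
$$
\rho:=\one_\Omega-\one_{\Omega_0},
$$
so that $z\rho\ge0$ and $V=g\int z\rho$.

\begin{Assumption}\label{energy}
There is $L>0$ such that, with $G:=\R^d\times(-h,L)$,
\begin{enumerate}
\item[(i)] $\Omega$ is a measurable subset of $G$, $\rho=0$ for $|z|\ge L$, and $z\rho\in L^1(G)$;
\item[(ii)] $\phi$ is the restriction to $\Omega$ of an element of $\dot H^1(G)$, also denoted by
$\phi$.
\end{enumerate}
\end{Assumption}

Of the equations \eqref{ww} we retain only the conservation of mass and of horizontal momentum. The
resulting notion is close to the variational solutions of \cite{VW11}.

\begin{Definition}\label{weak}
The pair $(\Omega,\phi)$ is a weak solution if, for all $f\in C^\infty_0(\R^{d+1})$,
\begin{align}
\int_\Omega(u-ce_1)\cdot\nabla f&=0,\label{mass}\\
\int_\Omega\big[u_j(u-ce_1)\cdot\nabla f+p\,\partial_jf\big]&=0,\qquad j=1,\ldots,d.\label{mom}
\end{align}
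\end{Definition}

The next lemma, proved in the appendix, shows that this framework contains the usual waves of finite
energy, including those with overhangs, corners or stagnation points.

\begin{Lemma}\label{classical}
Let $\Omega\subset\{z>-h\}$ be an open set with locally Lipschitz boundary. Suppose that it agrees
outside a bounded set with $\{-h<z<\eta(x)\}$, where $\eta\in L^2(\R^d)$ is bounded and Lipschitz
and $\inf\eta>-h$. Let $\phi$ solve \eqref{ww}, with $\nabla\phi\in C(\overline\Omega)\cap
L^2(\Omega)$ and with the boundary conditions holding almost everywhere. Then $(\Omega,\phi)$
satisfies Assumption \ref{energy} and is a weak solution.
\end{Lemma}

We now truncate the vector fields $x_j\partial_j$.

\begin{Definition}\label{fields}
Fix $\chi\in C^\infty_0(\R^d)$ with $\chi(x)=1$ for $|x|\le1$ and $\chi(x)=0$ for $|x|\ge2$. For
$r\ge1$ we set
$$
F_{1,r}(x):=x_1\chi(x/r),\qquad F_{j,r}(x):=x_j\,\chi\big(x_1/r^{d+2},x'/r\big),\quad j=2,\ldots,d.
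$$
\end{Definition}

\begin{Lemma}\label{Flemma}
\begin{enumerate}
\item[(a)] The first and second derivatives of $F_{j,r}$ are bounded uniformly in $r$. On each
bounded set, $F_{j,r}(x)=x_j$ for $r$ large.
\item[(b)] If $j\ge2$, then $\|\partial_1F_{j,r}\|_{H^1(\R^d)}\le Cr^{-1/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
On the support of $F_{j,r}$ one has $|x_j|\le2r$, and each derivative of the cutoff brings a factor
at most $C/r$. This gives (a). For $j\ge2$ the function $\partial_1F_{j,r}$ and its gradient are
bounded by $Cr^{-d-1}$, and their support has measure at most $Cr^{2d+1}$. This gives (b).
\end{proof}

Suppose that Assumption \ref{energy} holds, and set $\eta_\Omega(x):=\int\rho(x,z)\,\d z$. The
integral of $|z|$ over a subset of $\R$ of measure $m$ is at least $m^2/4$. Hence
$\eta_\Omega^2\le4\int z\rho\,\d z$, and so $\eta_\Omega\in L^2(\R^d)$.

Let $I:=(-\min\{h,2L\},L)$, and let $\zeta\in C^\infty(\R)$ be equal to $1$ on $[-L,\infty)$ and to
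$0$ on $(-\infty,-2L]$. For $f\in\dot H^1(G)$ define
$$
\overline f(x):=\frac1{|I|}\int_If(x,z)\,\d z,\qquad
\widetilde f(x,z):=\zeta(z)\big[f(x,z)-\overline f(x)\big].
$$
Then $f=\overline f+\widetilde f$ in $G\cap\{z>-L\}$, outside of which $\rho$ vanishes. Poincar\'e's
inequality on the interval $I$ yields
\begin{equation}\label{split}
\|\nabla\overline f\|_{L^2(\R^d)}+\|\widetilde f\|_{H^1(G)}\le C\|\nabla f\|_{L^2(G)}.
\end{equation}
Point (b) of the following lemma is a rigorous form of the relation ``speed times momentum equals
twice the kinetic energy''.

\begin{Lemma}\label{kinetic}
Suppose that Assumption \ref{energy} and Equation \eqref{mass} hold. Then
\begin{enumerate}
\item[(a)] for each $f\in H^1(G)$ with bounded support,
$\displaystyle\int_\Omega u\cdot\nabla f=c\int_G\rho\,\partial_1f$;
\item[(b)] $\displaystyle c\int\eta_\Omega\,\partial_1\overline\phi\,\d x
+\int_\Omega u\cdot\nabla\widetilde\phi=2K$.
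\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Equation \eqref{mass} extends to such $f$ by approximation, and $\int_{\Omega_0}\partial_1f=0$.

(b) If $f\in H^1(G)$ has bounded support, so has $\widetilde f$. Applying (a) to $f$ and to
$\widetilde f$ we get
\begin{equation}\label{dense}
\int_\Omega u\cdot\nabla f
=c\int\eta_\Omega\,\partial_1\overline f\,\d x+\int_\Omega u\cdot\nabla\widetilde f.
\end{equation}
By \eqref{split}, both sides are continuous for the seminorm $\|\nabla f\|_{L^2(G)}$. It remains to
approximate $\phi$ in this seminorm by functions with bounded support.

Let $\ell(y):=|x|$ if $h<\infty$, and $\ell(y):=|y-Le_z|$ if $h=\infty$. The set
$A_r:=G\cap\{r<\ell<2r\}$ is either the product of a connected annulus with a fixed interval, or half
of a spherical shell. Thus, if $a_r$ is the mean of $\phi$ on $A_r$ and $r\ge1$,
$$
\|\phi-a_r\|_{L^2(A_r)}\le Cr\|\nabla\phi\|_{L^2(A_r)}.
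$$
Let $\chi_r$ be a cutoff equal to $1$ for $\ell\le r$ and to $0$ for $\ell\ge2r$, with
$|\nabla\chi_r|\le C/r$. Then $f_r:=\chi_r(\phi-a_r)$ satisfies
$\|\nabla(f_r-\phi)\|_{L^2(G)}\le C\|\nabla\phi\|_{L^2(G\cap\{\ell>r\})}\to0$. So \eqref{dense}
holds for $f=\phi$.
\end{proof}

\section{Anisotropic virial formula}\label{vir}

In this section we prove the identities \eqref{virials} and deduce the absence of waves of finite
energy. We first subtract the rest state from \eqref{mom}. Under Assumption \ref{energy}, set
\begin{align*}
\M_j(f)&:=\int_\Omega\Big[u_j\,u\cdot\nabla f-\frac12|u|^2\partial_jf\Big]
-g\int_Gz\rho\,\partial_jf+c\int_G\rho\,\{\phi,f\}_j,\\
\{\phi,f\}_j&:=\partial_1\phi\,\partial_jf-\partial_j\phi\,\partial_1f
=\partial_1(\phi\,\partial_jf)-\partial_j(\phi\,\partial_1f).
\end{align*}
If $f\in C^\infty_0(\R^{d+1})$, then $z\partial_jf$ and $\{\phi,f\}_j$ are sums of horizontal
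derivatives, so their integrals over $\Omega_0$ vanish. Hence $\M_j(f)$ equals the left-hand side of
\eqref{mom}.

The expression $\M_j(F)$ also makes sense for $F\in C^\infty_0(\R^d)$, regarded as a function
independent of $z$. If $\vartheta\in C^\infty_0(\R)$ equals $1$ near $0$, then
$\M_j\big(F\vartheta(z/R)\big)\to\M_j(F)$ as $R\to\infty$, since $u\in L^2(\Omega)$ and $\rho=0$ for
$|z|\ge L$. In particular $\M_j(F)=0$ for a weak solution.

\begin{Lemma}\label{limits}
Suppose that Assumption \ref{energy} and Equation \eqref{mass} hold. Then
\begin{align*}
\lim_{r\to\infty}\M_1(F_{1,r})&=2K_1-K-V,\\
\lim_{r\to\infty}\M_j(F_{j,r})&=2K_j+K-V,\qquad j=2,\ldots,d.
\end{align*}
\end{Lemma}

\begin{proof}
By Lemma \ref{Flemma}.(a) and dominated convergence, the first two terms of $\M_j(F_{j,r})$ together
tend to $2K_j-K-V$, for every $j$. Since $\{\phi,f\}_1=0$, this proves the first formula.

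Let $j\ge2$ and $F:=F_{j,r}$. We write $\phi=\overline\phi+\widetilde\phi$ in the third term, and
apply Lemma \ref{kinetic}.(a) to $\widetilde\phi\,\partial_jF$. This gives
$$
c\int_G\rho\,\{\phi,F\}_j
=c\int\eta_\Omega\{\overline\phi,F\}_j\,\d x
+\int_\Omega u\cdot\nabla\big(\widetilde\phi\,\partial_jF\big)
-c\int_G\rho\,\partial_j\big(\widetilde\phi\,\partial_1F\big).
$$
Since $|\rho|\le\one_{\{|z|<L\}}$, the last term is bounded by
$C\|\widetilde\phi\|_{H^1(G)}\|\partial_1F\|_{H^1(\R^d)}$. It tends to $0$ by Lemma
\ref{Flemma}.(b). The functions $\eta_\Omega$, $\nabla\overline\phi$, $u$, $\widetilde\phi$ and
$\nabla\widetilde\phi$ are square integrable. So, by Lemma \ref{Flemma}.(a) and dominated
convergence, the sum of the other two terms tends to
$$
c\int\eta_\Omega\,\partial_1\overline\phi\,\d x+\int_\Omega u\cdot\nabla\widetilde\phi.
$$
This equals $2K$ by Lemma \ref{kinetic}.(b).
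\end{proof}

\begin{Theorem}\label{finite}
Let $d\ge2$, $h\in(0,\infty]$, $g>0$ and $c\in\R$. Let $(\Omega,\phi)$ be a weak solution satisfying
Assumption \ref{energy}, for instance a solution as in Lemma \ref{classical}. Then
$\Omega=\Omega_0$ up to a null set, and $\nabla\phi=0$ almost everywhere in $\Omega$.
\end{Theorem}

\begin{proof}
All the limits in Lemma \ref{limits} vanish, which proves \eqref{virials}. Eliminating $V$ we get
$$
0=2(K-K_1+K_2)=\int_\Omega\Big[u_2^2+\sum_{j=2}^du_j^2+u_z^2\Big].
$$
Therefore $u=u_1e_1$ almost everywhere in $\Omega$. Lemma \ref{kinetic}.(a) and the equation
$\M_1(f)=0$ now say that
$$
\partial_1\big(\one_\Omega u_1-c\rho\big)=0,\qquad
\partial_1\Big(\frac12\one_\Omega u_1^2-gz\rho\Big)=0
$$
as distributions on $\R^{d+1}$. The two functions in parentheses are thus constant on almost every
line parallel to $e_1$. On almost every such line, $\one_\Omega u_1$ is square integrable and $\rho$
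is bounded and integrable. Both constants are therefore zero. Hence $\one_\Omega u_1=c\rho$ and
$\frac12c^2\rho^2=gz\rho$ almost everywhere.

Since $\rho$ takes its values in $\{0,\pm1\}$, it follows that $|z|=c^2/(2g)$ at almost every point
where $\rho\ne0$. So $\rho=0$ almost everywhere, and then $\one_\Omega u_1=0$.
\end{proof}

\section{Energy in dilated regions}\label{reg}

In this section we drop the hypothesis of finite energy, and consider the following waves.

\begin{Assumption}\label{graph}
One has $\Omega=\{-h<z<\eta(x)\}$, where $\eta\in C^1(\R^d)$, $\eta>-h$, and
$|\eta|+|\nabla\eta|\to0$ at infinity. The potential $\phi\in C^1(\overline\Omega)\cap C^2(\Omega)$
solves \eqref{ww}. If $h<\infty$, then $\nabla\phi(y)\to0$ as $|y|\to\infty$ in $\overline\Omega$.
\end{Assumption}

We measure the size of such a wave by
$$
E(r):=\frac12\int_{\Omega\cap B_r}|u|^2+\frac g2\int_{|x|<r}\eta^2\,\d x.
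$$
For a function $f$ on $\overline\Omega$ we write $f^S(x):=f(x,\eta(x))$ and $f^B(x):=f(x,-h)$. We
also put $\xi:=\phi^S$ and $b:=\phi^B$. All terms involving $b$ are to be omitted when $h=\infty$.
The next lemma collects three standard conservation laws, and is proved in the appendix.

\begin{Lemma}\label{laws}
Under Assumption \ref{graph}, each $f\in C^1(\overline\Omega)$ with bounded support satisfies
\begin{align}
\int_\Omega u\cdot\nabla f&=c\int\eta\,\partial_1(f^S)\,\d x,\label{I1}\\
\int_\Omega\Big[u_1\,u\cdot\nabla f-\frac12|u|^2\partial_1f\Big]
&=\frac g2\int\eta^2\,\partial_1(f^S)\,\d x,\label{I2}\\
\int_\Omega\Big[u_z\,u\cdot\nabla f-\frac12|u|^2\partial_zf\Big]
&=\int(g\eta-c\partial_1\xi)f^S\,\d x+\frac12\int|\nabla b|^2f^B\,\d x.\label{I3}
\end{align}
\end{Lemma}

In finite depth, the bottom potential $b$ is an approximate solution of the linear long-wave
equation, in the following sense.

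\begin{Lemma}\label{long}
Suppose that Assumption \ref{graph} holds with $h<\infty$. Put $h_0:=\inf(h+\eta)>0$ and
$w(x):=\big(\int_{-h}^{\eta(x)}u_z^2\,\d z\big)^{1/2}$.
\begin{enumerate}
\item[(a)] The function $b$ is smooth, $|\phi(x,z)-b(x)|\le Cw(x)$ on $\overline\Omega$, and for
$j=1,\ldots,d$
$$
|\partial_jb(x)|^2+|\nabla\partial_jb(x)|^2\le C\int_{\Omega\cap\{|y-(x,-h)|<h_0\}}u_j^2.
$$
\item[(b)] There is a bounded function $\varepsilon\ge0$ on $\R^d$, tending to $0$ at infinity, such
that for all $F\in C^\infty_0(\R^d)$
\begin{equation}\label{Q}
\begin{split}
&\Big|\int\big(gh\nabla b\cdot\nabla F-c^2\partial_1b\,\partial_1F\big)\,\d x\Big|\\
&\qquad\le C\int w|\nabla^2F|\,\d x+\int\varepsilon\,(w+|\nabla b|)|\nabla F|\,\d x.
\end{split}
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The bound on $\phi-b$ is the Cauchy--Schwarz inequality. The even reflection of $\phi$ across
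the bottom is harmonic in $\{|z+h|<h_0\}$. The other claims are interior estimates for its
horizontal derivatives, which are harmonic and even.

(b) Let $m(x):=\int_{-h}^{\eta(x)}(\phi-b)\,\d z$. Then
$$
\int_{-h}^{\eta}\nabla_x\phi\,\d z=(h+\eta)\nabla b+\nabla m-(\xi-b)\nabla\eta.
$$
So \eqref{I1} with $f=F$ reads
$$
h\int\nabla b\cdot\nabla F\,\d x=c\int\eta\,\partial_1F\,\d x
+\int\big[m\Delta F+\big((\xi-b)\nabla\eta-\eta\nabla b\big)\cdot\nabla F\big]\,\d x.
$$
Next, \eqref{I3} with $f=\partial_1F$ gives
$$
g\int\eta\,\partial_1F\,\d x
=\int\Big[c\,\partial_1b\,\partial_1F-c(\xi-b)\partial_1^2F-\frac12|\nabla b|^2\partial_1F\Big]\d x
+\int_\Omega u_z\,u\cdot\nabla\partial_1F.
$$
We eliminate $\int\eta\,\partial_1F\,\d x$ between these equalities. Since $|m|+|\xi-b|\le Cw$ and
$u$ is bounded, we obtain \eqref{Q} with $\varepsilon:=C(|\eta|+|\nabla\eta|+|\nabla b|)$.
\end{proof}

We shall show that, for $c^2\ne gh$, it is impossible to have
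\begin{equation}\label{absurd}
E(r)\to\infty\qquad\text{and}\qquad E(r)=O(r^\alpha)\text{ for some }\alpha\in(0,1).
\end{equation}
Until the end of the proof of Lemma \ref{measures} we suppose that Assumption \ref{graph} and
\eqref{absurd} hold. Fix $\beta\in(\alpha,1)$, let $r_k$ be a point where $r^{-\beta}E(r)$ attains
its maximum on $[k,\infty)$, and put $E_k:=E(r_k)$. Then
\begin{equation}\label{doubling}
r_k\to\infty,\qquad E_k\to\infty,\qquad E(\lambda r_k)\le\lambda^\beta E_k\quad
\text{for all }\lambda\ge1.
\end{equation}
We pass to subsequences without changing the notation, and we write $\theta_k:=\theta(\cdot/r_k)$
for a function $\theta$ on $\R^{d+1}$ or $\R^d$.

Each vertical column $\{|x|<R\}$ carries a finite energy. This is clear if $h<\infty$. If
$h=\infty$, the mean value inequality gives $|u|^2\le C|z|^{-d-1}E(2|z|)\le C|z|^{\alpha-d-1}$ in the
column for large $|z|$. Since $E_k\to\infty$, it follows from \eqref{doubling} that
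\begin{equation}\label{negl}
\int_{\Omega\cap B_{\lambda r_k}}\varepsilon|u|^2
+\int_{|x|<\lambda r_k}\varepsilon\,\big(\eta^2+|\nabla b|^2\big)\,\d x=o(E_k)
\end{equation}
for each $\lambda$ and each bounded function $\varepsilon(x)\ge0$ which tends to $0$ at infinity.
For the term with $b$ we have used Lemma \ref{long}.(a).

The next lemma says that no flow survives at the scale $r_k$.

\begin{Lemma}\label{macro}
Let $c^2\ne gh$. There are constants $a_k$ such that, for each $\lambda\ge1$,
$$
\int_{\Omega\cap B_{\lambda r_k}}|\phi-a_k|^2
+\int_{|x|<\lambda r_k}\big(|\xi-a_k|^2+|b-a_k|^2\big)\,\d x=o(r_k^2E_k).
$$
\end{Lemma}

\begin{proof}
(i) Let $h=\infty$. On $\{z<0\}$ put $\phi^\flat(x,z):=\phi(x,z+\eta(x))$ and
$$
\Phi_k(y):=\big(r_k^{d-1}/E_k\big)^{1/2}\big[\phi^\flat(r_ky)-a_k\big],
$$
where $a_k$ is such that $\Phi_k$ has mean zero on $B_1\cap\{z<0\}$. By \eqref{doubling},
$\int_{B_\lambda\cap\{z<0\}}|\nabla\Phi_k|^2\le C\lambda^\beta$ for $\lambda\ge1$. So $\Phi_k$
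converges to some $\Phi$, weakly in $H^1$ and strongly in $L^2$ on each half-ball.

Let $\theta\in C^\infty_0(\R^{d+1})$ and take $f(x,z)=\theta_k(x,z-\eta(x))$ in \eqref{I1}. After the
change of variables, $u\cdot\nabla f$ differs from $\nabla\phi^\flat\cdot\nabla\theta_k$ by at most
$C|\nabla\eta||u||\nabla\theta_k|$. By the Cauchy--Schwarz inequality and \eqref{negl},
$$
\big(E_kr_k^{d-1}\big)^{1/2}\int_{z<0}\nabla\Phi_k\cdot\nabla\theta
=o\big(E_k^{1/2}r_k^{(d-1)/2}\big)+O\big(E_k^{1/2}r_k^{(d-2)/2}\big).
$$
Hence the even extension of $\Phi$ is harmonic on $\R^{d+1}$. As
$\int_{B_\lambda}|\nabla\Phi|^2\le C\lambda^\beta$, the mean value inequality gives $\nabla\Phi=0$,
and so $\Phi=0$. The strong convergence of $\Phi_k$ is now the claim for $\phi$. The trace inequality
for $\Phi_k$ gives $\int_{|x|<\lambda r_k}|\xi-a_k|^2\,\d x=O(r_kE_k)$.

(ii) Let $h<\infty$. On $\R^d$ put
$$
\Phi_k(x):=\big(r_k^{d-2}/E_k\big)^{1/2}\big[b(r_kx)-a_k\big],
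$$
with $a_k$ such that $\Phi_k$ has mean zero on the unit ball. Lemma \ref{long}.(a) and
\eqref{doubling} give $\int_{|x|<\lambda}|\nabla\Phi_k|^2\,\d x\le C\lambda^\beta$. So $\Phi_k$
converges to some $\Phi$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. For
$F=\theta_k$ with $\theta\in C^\infty_0(\R^d)$, the right-hand side of \eqref{Q} is
$o\big(E_k^{1/2}r_k^{(d-2)/2}\big)$ by \eqref{negl}. Therefore
$$
gh\,\Delta\Phi=c^2\partial_1^2\Phi,\qquad
\int_{|x|<\lambda}|\nabla\Phi|^2\,\d x\le C\lambda^\beta\quad(\lambda\ge1).
$$
These two properties imply $\nabla\Phi=0$. To see it we may mollify, and thus assume $\Phi$ smooth.
If $c^2<gh$, then $\Phi$ is harmonic after a rescaling of $x_1$, and we conclude as in (i). If
$c^2>gh$, then $\Phi$ solves a wave equation with time variable $x_1$. Fix a ball in a hyperplane
$\{x_1=t\}$. For $\lambda$ large and all $t'\in[\lambda,2\lambda]$, the energy of $\Phi$ in this ball
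is at most its energy in $\{x_1=t',\,|x'|<C\lambda\}$, by finite speed of propagation. Averaging over
$t'$ gives the bound $C\lambda^{\beta-1}$, which tends to $0$.

Thus $\Phi=0$, which proves the claim for $b$. The claims for $\phi$ and $\xi$ follow from
$|\phi-b|\le Cw$.
\end{proof}

By \eqref{doubling} we may assume that the following limits exist for all continuous $\theta$ with
compact support in $\R^{d+1}$:
\begin{gather*}
\mu_{ij}(\theta):=\lim_k\frac1{E_k}\int_\Omega\theta_ku_iu_j,\qquad i,j\in\{1,\ldots,d,z\},\\
\nu(\theta):=\lim_k\frac g{E_k}\int\theta_k(x,0)\,\eta^2\,\d x,\qquad
\gamma_j(\theta):=\lim_k\frac1{E_k}\int\theta_k(x,0)(\partial_jb)^2\,\d x.
\end{gather*}
They are Radon measures, the $\gamma_j$ being defined only for $h<\infty$. Put
$\mu:=\sum_i\mu_{ii}$ and $\mu':=\mu-\mu_{11}$. Then $|\mu_{ij}|\le\mu$, $0\le\mu'\le\mu$, and
\begin{equation}\label{size}
(\mu+\nu)(\overline{B_1})\ge2,\qquad\mu(B_\lambda)\le2\lambda^\beta\quad(\lambda\ge1).
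\end{equation}

\begin{Lemma}\label{measures}
Let $c^2\ne gh$. Then
\begin{enumerate}
\item[(a)] $\mu=\nu$. In particular all the measures above are carried by $\{z=0\}$, which we
identify with $\R^d$;
\item[(b)] there is a constant $C_0>0$ such that $\mu\le C_0\mu'$;
\item[(c)] $\mu'(\partial_1\theta)=\sum_{j=2}^d\mu_{1j}(\partial_j\theta)$ for all
$\theta\in C^\infty_0(\R^d)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\theta\in C^\infty_0(\R^{d+1})$. The functions $\theta_k^S$ and $\theta_k^B$ differ from
$\theta_k(\cdot,0)$ by $O(1/r_k)$, so they may be used in its place in the definitions of $\nu$ and
$\gamma_j$.

(a) Equation \eqref{I1} with $f=\theta_k(\phi-a_k)$ and Lemma \ref{macro} give
$$
\int_\Omega\theta_k|u|^2=c\int\theta_k^S\,\eta\,\partial_1\xi\,\d x+o(E_k).
$$
Now take $f=\theta_k\eta$ in \eqref{I3}. Since $|f|+|\nabla f|\le C(|\eta|+|\nabla\eta|)$, the
left-hand side and the bottom term are $o(E_k)$ by \eqref{negl}. So
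$$
g\int\theta_k^S\,\eta^2\,\d x=c\int\theta_k^S\,\eta\,\partial_1\xi\,\d x+o(E_k).
$$
Comparing the two equalities we get $\mu=\nu$.

(b) Take $f=(z-\eta)\theta_k$ in \eqref{I3}. Then $f^S=0$ and
$$
\nabla f=\theta_ke_z+(z\nabla\theta)_k+O(|\eta|+|\nabla\eta|).
$$
The function $z\nabla\theta$ vanishes on the support of $\mu$, and the last term is negligible by
\eqref{negl}. In the limit we obtain $\mu=2\mu_{zz}\le2\mu'$ if $h=\infty$, which proves (b) in that
case. If $h<\infty$, then $f^B=-(h+\eta)\theta_k^B$, and we obtain
\begin{equation}\label{rellich}
\mu=2\mu_{zz}+h\sum_{j=1}^d\gamma_j.
\end{equation}

Let now $0\le\theta\in C^\infty_0(\R^d)$. Lemma \ref{long}.(a) and Fubini's theorem give, with $C$
independent of $\theta$,
$$
\gamma_j(\theta)\le C\mu_{jj}(\theta),\qquad
\limsup_k\frac1{E_k}\int\theta_k|\nabla^2b|^2\,\d x\le C\mu(\theta).
$$
In particular $\gamma_j\le C\mu'$ for $j\ge2$. To bound $\gamma_1$, take $F=\theta_k(b-a_k)$ in
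\eqref{Q}. By Lemma \ref{macro}, the functions $\nabla F-\theta_k\nabla b$ and
$\nabla^2F-\theta_k\nabla^2b$ have $L^2$ norm $o(E_k^{1/2})$. Using \eqref{negl} and the
Cauchy--Schwarz inequality, we find
$$
\Big|(gh-c^2)\gamma_1(\theta)+gh\sum_{j=2}^d\gamma_j(\theta)\Big|
\le C\mu_{zz}(\theta)^{1/2}\mu(\theta)^{1/2}.
$$
As $c^2\ne gh$ and $\mu_{zz}\le\mu'\le\mu$, this and \eqref{rellich} imply
$\mu(\theta)\le C\mu'(\theta)^{1/2}\mu(\theta)^{1/2}$. Point (b) follows.

(c) Extend $\theta\in C^\infty_0(\R^d)$ to an element of $C^\infty_0(\R^{d+1})$ independent of $z$
near $z=0$. Take $f=r_k\theta_k$ in \eqref{I2} and divide by $E_k$. In the limit,
$$
\sum_{j=1}^d\mu_{1j}(\partial_j\theta)-\frac12\mu(\partial_1\theta)=\frac12\nu(\partial_1\theta).
$$
Since $\nu=\mu$, this is the claim.
\end{proof}

One more anisotropic dilation, damped by a weight whose level sets are elongated ellipsoids,
completes the argument.

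\begin{Theorem}\label{growth}
Let $d\ge2$, $h\in(0,\infty]$, $g>0$ and $c^2\ne gh$ (no restriction if $h=\infty$). Suppose that
Assumption \ref{graph} holds and that $E(r)=O(r^\alpha)$ as $r\to\infty$, for some $\alpha<1$. Then
$\eta=0$ and $\phi$ is constant.
\end{Theorem}

\begin{proof}
If $E$ is bounded, the result follows from Lemma \ref{classical} and Theorem \ref{finite}. Otherwise
\eqref{absurd} holds and Lemma \ref{measures} applies. Fix $s\in(\beta,1)$ and $\delta>0$, and put
$$
\omega(x):=\big(1+x_1^2+\delta^2|x'|^2\big)^{1/2},\qquad\theta(x):=x_1\,\omega(x)^{-s}.
$$
Then
$$
(1-s)\omega^{-s}\le\partial_1\theta\le\omega^{-s},\qquad
|\partial_j\theta|\le\delta\omega^{-s}\quad(j\ge2).
$$
By \eqref{size}, $\omega^{-s}$ is $\mu$-integrable. We apply Lemma \ref{measures}.(c) to
$\theta\chi(\cdot/\lambda)$. The terms in which $\chi$ is differentiated are $O(\lambda^{\beta-s})$,
so the identity holds for $\theta$ itself. With Lemma \ref{measures}.(b) we get
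$$
\frac{1-s}{C_0}\,\mu(\omega^{-s})\le\mu'(\partial_1\theta)\le(d-1)\,\delta\,\mu(\omega^{-s}).
$$
For $\delta$ small this forces $\mu=0$. Then $\nu=0$ as well, which contradicts \eqref{size}.
\end{proof}

\begin{Remark}
Let $d=2$ and $c\ne0$. The linearised equations have the solutions
$\eta(x)={\rm Re}\int_\Gamma a(k)\,{\rm e}^{ik\cdot x}\,\d\Gamma(k)$, where $\Gamma$ is a short arc,
with nonzero curvature, of the curve $c^2k_1^2=g|k|\tanh(h|k|)$, and $a\in C^\infty_0(\Gamma)$. They
are $O(|x|^{-1/2})$, and their energy in $B_r$ is of order $r$. So the range $\alpha<1$ cannot be
enlarged at the linear level. The plane solitary waves of \cite{AT81,FH54} solve the full problem and
also have $E(r)$ of order $r$, but they do not decay along their crest.

We do not know whether Theorem \ref{growth} holds under the hypothesis $E(r)=o(r)$. At the critical
speed $c^2=gh$, our result is Theorem \ref{finite} only.
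\end{Remark}

Lemma \ref{limits} uses neither the condition $p=0$ nor the sign of $g$. The two examples below take
advantage of this. In both of them the surface is the graph of a bounded Lipschitz function
$\eta\in C^2(\R^d)\cap L^2(\R^d)$ at positive distance from the rigid boundaries, and the velocities
are square integrable and continuous up to the boundary.

\begin{Example}[Interfacial waves]
Let the graph of $\eta$ separate two irrotational fluids with distinct densities $\varrho_\pm>0$.
Each fluid is either bounded by a horizontal wall or infinitely deep. Both satisfy the kinematic
conditions of \eqref{ww}, and $\varrho_+p_+=\varrho_-p_-$ on the interface. The boundary terms of the
two fluids cancel, so that $\varrho_+\M_j^+(F)+\varrho_-\M_j^-(F)=0$. Lemma \ref{limits} applies to
the lower fluid, and to the upper one after the change $(z,g)\mapsto(-z,-g)$. It gives
$$
\sum_\pm\varrho_\pm\big(K^\pm-K_1^\pm+K_2^\pm\big)=0.
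$$
Each potential is thus a harmonic function with gradient parallel to $e_1$. This gradient is then
constant, hence zero. The pressure condition becomes $(\varrho_+-\varrho_-)g\eta=0$. So there is no
nontrivial interfacial wave of this kind for $d\ge2$.
\end{Example}

\begin{Example}[Surface tension]
Let $d=2$, $\nabla\eta\in L^2(\R^2)$ and $J:=(1+|\nabla\eta|^2)^{1/2}$. Replace the last equation of
\eqref{ww} by $p=-\sigma\,{\rm div}(\nabla\eta/J)$, with $\sigma>0$. The divergence theorem now gives
$$
\M_j(F)=\sigma\int\Big[(J-1)\partial_jF-\frac{\partial_j\eta\,\nabla\eta\cdot\nabla F}J\Big]\d x.
$$
By Lemma \ref{limits}, Formula \eqref{main} is replaced by
$$
\int_\Omega\big(2u_2^2+u_z^2\big)=\sigma\int\frac{(\partial_1\eta)^2-(\partial_2\eta)^2}J\,\d x.
$$
A localised gravity-capillary wave is therefore steeper, on average, along its direction of motion
than across it. For long waves one has formally
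$\int_\Omega u_z^2\approx\frac13gh^2\int(\partial_1\eta)^2\,\d x$, and the identity then requires
$\sigma>gh^2/3$. This is the range in which such waves are constructed in \cite{GS08}.
\end{Example}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{classical}]
Since $u$ is curl-free and divergence-free, the vector fields $u-ce_1$ and $u_j(u-ce_1)+pe_j$,
$j\le d$, are divergence-free in $\Omega$. They are continuous on $\overline\Omega$, and by
\eqref{ww} their normal components vanish almost everywhere on $\partial\Omega$. The divergence
theorem gives \eqref{mass} and \eqref{mom}.

Let $\Omega_\eta:=\{-h<z<\eta(x)\}$. Choose $R$ such that $\Omega$ and $\Omega_\eta$ agree outside
$B_R$, and take $L>\max\{R,\sup|\eta|\}$. Point (i) of Assumption \ref{energy} is then clear. For
point (ii), choose $\kappa\in(0,1)$ with $2\kappa L<h+\inf\eta$, and define
$T:G\to\overline{\Omega_\eta}$ by
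$$
T(x,z):=\begin{cases}(x,z)&\text{if }z\le\eta(x),\\
\big(x,\eta(x)-\kappa[z-\eta(x)]\big)&\text{if }z>\eta(x).\end{cases}
$$
This map is continuous, is bi-Lipschitz on each side of the graph, and moves points by at most $4L$.
Let $\chi_0\in C^\infty_0(\R^{d+1})$ be equal to $1$ on $B_{R+4L}$, and regard $(1-\chi_0)\phi$ as a
function on $\Omega_\eta$. Then $[(1-\chi_0)\phi]\circ T$ belongs to $\dot H^1(G)$ and vanishes in
$B_R$, so it agrees with $(1-\chi_0)\phi$ on $\Omega$. The function $\chi_0\phi\in H^1(\Omega)$ has
bounded support, so it extends to $H^1(\R^{d+1})$ because $\partial\Omega$ is locally Lipschitz. The
sum of the two extensions has the required property.
\end{proof}

\begin{proof}[Proof of Lemma \ref{laws}]
The fields $u$, $X:=u_1u-\frac12|u|^2e_1$ and $Z:=u_zu-\frac12|u|^2e_z$ are divergence-free in
$\Omega$. Let $N:=(-\nabla\eta,1)$. On $S$ one has $u\cdot N=-c\partial_1\eta$,
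$cu_1-\frac12|u|^2=g\eta$ and $\partial_1\xi=u_1+u_z\partial_1\eta$. It follows that
$$
X\cdot N=-g\eta\,\partial_1\eta,\qquad Z\cdot N=g\eta-c\partial_1\xi.
$$
On the bottom, the outward normal components of $u$, $X$ and $Z$ are $0$, $0$ and
$\frac12|\nabla b|^2$. The three identities follow from the divergence theorem, with one integration
by parts in $x_1$ for \eqref{I1} and \eqref{I2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ23} T. Alazard and C. Zuily. Virial theorems and equipartition of energy for
water-waves. Preprint, 2023.

\bibitem{AT81} C. J. Amick and J. F. Toland. On solitary water-waves of finite amplitude.
\emph{Arch. Rational Mech. Anal.} 76 (1981), 9--95.

\bibitem{BO82} T. B. Benjamin and P. J. Olver. Hamiltonian structure, symmetries and conservation
laws for water waves. \emph{J. Fluid Mech.} 125 (1982), 137--185.

\bibitem{dBS97} A. de Bouard and J.-C. Saut. Solitary waves of generalized Kadomtsev--Petviashvili
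equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997), 211--236.

\bibitem{BGW18} B. Buffoni, M. D. Groves and E. Wahl\'en. A variational reduction and the existence
of a fully localised solitary wave for the three-dimensional water-wave problem with weak surface
tension. \emph{Arch. Ration. Mech. Anal.} 228 (2018), 773--820.

\bibitem{BGW22} B. Buffoni, M. D. Groves and E. Wahl\'en. Fully localised three-dimensional
gravity-capillary solitary waves on water of infinite depth. \emph{J. Math. Fluid Mech.} 24 (2022).

\bibitem{Cha69} S. Chandrasekhar. \emph{Ellipsoidal figures of equilibrium}. Yale University Press,
1969.

\bibitem{Cra02} W. Craig. Non-existence of solitary water waves in three dimensions.
\emph{Phil. Trans. R. Soc. Lond. A} 360 (2002), 2127--2135.

\bibitem{FH54} K. O. Friedrichs and D. H. Hyers. The existence of solitary waves.
\emph{Comm. Pure Appl. Math.} 7 (1954), 517--550.

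\bibitem{GT07} C. G\'erard and R. Tiedra de Aldecoa. Generalized definition of time delay in
scattering theory. \emph{J. Math. Phys.} 48 (2007), 122101.

\bibitem{GS08} M. D. Groves and S.-M. Sun. Fully localised solitary-wave solutions of the
three-dimensional gravity-capillary water-wave problem. \emph{Arch. Ration. Mech. Anal.} 188 (2008),
1--91.

\bibitem{HHS22} S. V. Haziot, V. M. Hur, W. A. Strauss, J. F. Toland, E. Wahl\'en, S. Walsh and
M. H. Wheeler. Traveling water waves --- the ebb and flow of two centuries.
\emph{Quart. Appl. Math.} 80 (2022), 317--401.

\bibitem{Hur12} V. M. Hur. No solitary waves exist on 2D deep water. \emph{Nonlinearity} 25 (2012),
3301--3312.

\bibitem{IT20} M. Ifrim and D. Tataru. No solitary waves in 2D gravity and capillary waves in deep
water. \emph{Nonlinearity} 33 (2020), 5457--5476.

\bibitem{LH74} M. S. Longuet-Higgins. On the mass, momentum, energy and circulation of a solitary
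wave. \emph{Proc. R. Soc. Lond. A} 337 (1974), 1--13.

\bibitem{Rel43} F. Rellich. \"Uber das asymptotische Verhalten der L\"osungen von
$\Delta u+\lambda u=0$ in unendlichen Gebieten. \emph{Jber. Deutsch. Math.-Verein.} 53 (1943),
57--65.

\bibitem{Sta47} V. P. Starr. Momentum and energy integrals for gravity waves of finite height.
\emph{J. Mar. Res.} 6 (1947), 175--193.

\bibitem{Tie07} R. Tiedra de Aldecoa. Anisotropic Lavine's formula and symmetrised time delay in
scattering theory. arXiv:0710.0146.

\bibitem{VW11} E. Varvaruca and G. S. Weiss. A geometric approach to generalized Stokes conjectures.
\emph{Acta Math.} 206 (2011), 363--403.

\bibitem{Whe18} M. H. Wheeler. Integral and asymptotic properties of solitary waves in deep water.
\emph{Comm. Pure Appl. Math.} 71 (2018), 1941--1956.

\end{thebibliography}

\end{document}
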